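# Spaces of symplectic balls through isotropic twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two constructions are developed here: (1) a version of the squared Dehn twist for isotropic surfaces in symplectic manifolds of dimension at least six; (2) embeddings of very long isotropic surfaces with neighbourhoods of controlled size.

From them we deduce that for every $0<a<1/2$, the space of symplectic embeddings of the six-ball of capacity $a$ into the six-ball of capacity one has infinite-dimensional rational homotopy. No genericity or rationality of $a$ is assumed. Similar statements hold in higher dimensions, and in every closed symplectic manifold of dimension at least six for every sufficiently small capacity. For two balls in the six-ball, a single homotopy group can have infinite rank.

## 1 Introduction

### 1.1 Motivations and overview

Mak and Wu [MW] study Dehn twists and projective twists through their action on Fukaya categories. Behind their categorical question on Milnor fibres lies a geometric one: how much of the four-dimensional picture of symplectomorphism groups, which rests on Gromov's theorem [Gr1], survives in higher dimensions? They point out that this is unknown even for the ball. We show that the picture breaks down in dimension six for the region between two concentric balls. The cause is a relative of the $\mathbb{CP}^1$-twist which needs no Lagrangian submanifold.

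Let $B(a)\subset\mathbb C^n$ be the closed ball of capacity $a$, and $\mathbb B$ the open ball of capacity one. Write $\mathcal E(a;M)$ for the space of symplectic embeddings $B(a)\to M$. The derivative at the centre gives a map
$$\mathrm{jet}:\mathcal E(a;M)\to \mathrm{Fr}(M)$$
to the symplectic frame bundle. It is a weak equivalence for $M=\mathbb C^n$, and for closed $M$ it becomes one in the limit $a\to0$ [AKP1, §2].

In dimension four, $\mathcal E(a;\mathbb B)$ is connected [Mc], and for $\mathbb{CP}^2$ the jet map is a weak equivalence for every $a$ [Pi]. In $S^2\times S^2$ the homotopy type can change at a critical capacity [LP, ALP]. Anjos, Kędra and Pinsonnault ask whether sufficiently small balls always behave like framed points [AKP1, AKP2]. In higher dimensions, Chaidez and Munteanu found essential tori of unitary maps in spaces of ellipsoid embeddings [CM]. These tori come from frames, whereas our classes do not.

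### 1.2 Balls of every capacity

Put
$$\mathcal K_j(a;M)=\ker\big(\pi_j\mathcal E(a;M)\otimes\mathbb Q\to\pi_j\mathrm{Fr}(M)\otimes\mathbb Q\big),$$
with any base point.

**Theorem 1.1.** *Let $n\ge3$, and let $M$ be $\mathbb B$, or $\mathbb{CP}^n$ with lines of area one. For every real number $0<a<\frac{n-1}{n+1}$, we have $\mathcal K_j(a;M)\neq0$ for infinitely many $j$.*

**Corollary 1.2.** *For the same $n$ and $a$, the group of compactly supported symplectomorphisms of $\mathbb B$ which fix $B(a)$ pointwise has non-zero rational homotopy in infinitely many degrees.*

**Theorem 1.3.** *Let $M$ be a closed connected symplectic manifold of dimension at least six. There is $a_0>0$ such that for every $0<a<a_0$, we have $\mathcal K_j(a;M)\ne0$ for infinitely many $j$.*

Thus there is no small capacity at which balls behave like framed points. For packings, finiteness fails in a single degree.

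**Theorem 1.4.** *The third homotopy group of the space of symplectic embeddings $B(3/5)\sqcup B(1/5)\to\mathbb B\subset\mathbb C^3$ has infinite rank. For any rational capacities with $0<a_2<1/2<a_1$ and $a_1+a_2<1$, some homotopy group of the corresponding space has infinite rank.*

### 1.3 Twists along isotropic surfaces

The total space of $\mathcal O(-2)\to\mathbb{CP}^1$ deforms to affine quadrics, parametrised by the non-zero elements of $H^1(\mathcal O(-2))=\mathbb C$. The monodromy around the origin is the squared Dehn twist, that is, the $\mathbb{CP}^1$-twist. Kronheimer [Kr] and Seidel [Se2] showed how the holomorphic sphere over the origin governs this family. Seidel [Se1] and Lê–Ono [LO] used curve counts in families in higher dimensions.

We replace $\mathcal O(-2)$ by a negative bundle $N$ of rank $n-1$ over a curve. The vanishing sphere becomes a subcritical isotropic surface, and the circle becomes the unit sphere in $H^1(N)$. The $h$-principle lets us place this model in a blow-up, across the exceptional divisor. Blowing down gives a sphere of ball embeddings, which family Gromov–Witten invariants detect.

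### 1.4 Thick embeddings

An isotropic surface has zero area. For a ball in $\mathbb B$, this forces $a=d/m$, where $d$ and $m$ count the intersections with the outer and inner boundaries. The main difficulty is to reach all other capacities. A sphere constructed at $d/m$ extends to slightly larger balls, but how much larger depends on the thickness of a surface whose complexity grows with $m$.

We embed such surfaces with neighbourhoods of size $m^{-3/5}$, by a random perturbation in the spirit of Gromov–Guth [GG]. This suffices to cover the gap $a-d/m=O(m^{-2})$ left by continued fractions.

**Remark 1.5.** We do not decide whether $\mathrm{Ham}_c(B^6)$ is contractible: the classes of Corollary 1.2 die in that group. Nor do we decide whether $\mathcal E(a;\mathbb B)$ is connected in dimension six. The bound $\frac{n-1}{n+1}$ is the capacity of the monotone blow-up, where our method stops.

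**Conventions.** Throughout, $n\ge3$ and $(M^{2n},\omega)$ is closed and connected. The subset $H\subset M$ is either empty or a hyperplane in $M=\mathbb{CP}^n$, so that $\mathbb B=\mathbb{CP}^n\setminus H$. For $a=(a_1,\dots,a_r)$, we write $\mathcal E(a)$ for the space of embeddings $\bigsqcup B(a_i)\to M\setminus H$. Families are taken piecewise smooth. The letters $c,C$ denote positive constants independent of the covering degree $\nu$ introduced in Section 3.

## 2 Review of blow-ups and family Gromov–Witten invariants

### 2.1 Blowing down in families

Let $X$ be the blow-up of $M$ along an element of $\mathcal E(a)$, with exceptional divisors $E_i$ and line classes $L_i\in H_2(E_i)$. Set $D=H\cup E_1\cup\dots\cup E_r$.

Call a symplectic form $\Omega$ on $X$ *admissible of capacity $a$* if $D$ is symplectic and $[\Omega]=[\omega]-\sum a_i\mathrm{PD}(E_i)$. All our forms will be connected to the blow-up form through admissible ones. For $A=\Gamma-\sum m_iL_i$ with $\Gamma\in H_2(M)$, and $|m|=\sum m_i$, we have
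$$A\cdot E_i=m_i,\qquad \Omega(A)=\omega(\Gamma)-\sum m_ia_i,\qquad c_1(A)=c_1(\Gamma)-(n-1)|m|.$$

A *realisation* of a family $\Omega_b$ of admissible forms of capacities $a(b)$ consists of embeddings $\varphi_b\in\mathcal E(a(b))$, together with symplectomorphisms, respecting $D$, from $(X,\Omega_b)$ to the blow-ups along $\varphi_b$. The following is the usual blow-down argument [MP] with parameters.

**Lemma 2.1.** *Let $\Omega_b$, $b\in P$, be admissible forms, and let $Q$ be a strong deformation retract of $P$. Any realisation over $Q$ extends over $P$.*

*Proof.* Consider a path $\Omega_s$ with a realisation at $s=0$. Moser's theorem identifies $(E_i,\Omega_s)$ with projective space with lines of area $a_i(s)$, continuing the given identification. The symplectic neighbourhood theorem continues the standard neighbourhoods of the $E_i$.

Blowing down gives a path of closed symplectic manifolds containing $H$ and balls disjoint from $H$. Their forms are cohomologous, since their classes agree away from the balls. Apply Moser's theorem again, choosing the primitives to vanish on the symplectic normal bundle of $H$, so that the isotopy preserves $H$.

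Each step can be performed with parameters and is stationary along constant paths. Apply this to the tracks of the retraction. ∎

### 2.2 Curves in families

Let $\mathcal X\to S$ be a symplectic fibre bundle with closed $2n$-dimensional fibres over a closed oriented $2k$-manifold. Let $A$ be a locally constant homology class in the fibres, and suppose that
$$k=-c_1(A)+(n-3)(g-1).\tag{2.1}$$
Then genus $g$ stable maps to the fibres in class $A$ have virtual dimension zero. Their virtual count $GW_{g,A}(\mathcal X)\in\mathbb Q$ is constructed in [Ru, §4] and [LO, §3], the latter using [FO]. We use three standard properties.

1. If, for some fibrewise tame almost complex structure, the moduli space consists of regular points without automorphisms, then $GW_{g,A}$ is their signed count.
2. It is invariant under deformation of the fibrewise symplectic form.
3. It is additive, and invariant under oriented bordism of bundles.

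**Lemma 2.2.** *Suppose that $H_{2k}(\mathrm{Conf}_r(M\setminus H);\mathbb Q)=0$. Then $GW_{g,A}$ vanishes on the bundle of blow-ups defined by any map $S^{2k}\to\mathcal E(a)$.*

*Proof.* Shrinking the balls deforms the bundle. Once they are small, the Alexander trick deforms them to standard Darboux balls, which up to unitary reparametrisation depend only on their centres [AKP1, §2]. So the bundle is a deformation of one pulled back along the map of centres $S^{2k}\to \mathrm{Conf}_r(M\setminus H)$.

Rational stable homotopy equals rational homology, so a multiple of this map is null-bordant. The bundle of small blow-ups extends over the bordism. Now use properties 2 and 3. ∎

## 3 Twists along isotropic surfaces

### 3.1 The local model

**Definition 3.1.** A *model* consists of:

- a closed Riemann surface $(\Sigma_1,j)$ with an area form $\sigma$ of area one, and finitely many marked points;
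- a sum $N=\bigoplus_{l=1}^{n-1}N_l$ of Hermitian holomorphic line bundles, where $N_l$ has degree $-e_l<0$ and curvature $2\pi i e_l\sigma$;
- a nowhere vanishing harmonic form $\beta_*\in\Omega^{0,1}(\Sigma_1;N)$, with $\int|\beta_*|^2\sigma\ge1$.

Here $|\beta|=|\beta(\xi)|$ for a unit tangent vector $\xi$. A $(0,1)$-form is harmonic exactly when $d^\nabla\beta=0$. The Hodge star identifies harmonic forms with holomorphic sections of $K\otimes N^*$.

If $\Sigma_1$ has positive genus, fix a non-separating circle $\gamma$ missing the marked points. Let $\Sigma=\Sigma_\nu$ be the cyclic cover made of $\nu$ copies of $\Sigma_1$ cut along $\gamma$, and pull all data back to it. In genus zero, take $\nu=1$.

Let $\pi:W\to\Sigma$ be the total space of $N$, with its natural metric and tautological section $v$. Put $W_R=\{|v|\le R\}$. Write $\varpi(u,w)=\mathrm{Re}\langle iu,w\rangle$ for the symplectic form of the fibres. For harmonic $\beta$, set
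$$\lambda_\beta=\tfrac12\varpi(v,\nabla v)+\varpi(v,\beta),\qquad \eta=\nabla v+\beta,\qquad \kappa=\pi\sum e_l|v_l|^2 .$$
Since $\beta(j\xi)=-i\beta(\xi)$, the two-form $\varpi(\beta\,\cdot,\beta\,\cdot)$ equals $-|\beta|^2\sigma$. Differentiating and completing the square gives
$$d\lambda_\beta=\varpi(\eta\,\cdot,\eta\,\cdot)+(|\beta|^2+\kappa)\,\sigma.\tag{3.1}$$
In particular $\omega_*=d\lambda_{\beta_*}$ is symplectic. Its zero section is isotropic and its fibres are symplectic.

Let $J_\beta$ be the almost complex structure for which $d\pi$ and $\eta$ are complex linear. It is compatible with $\varpi(\eta\,\cdot,\eta\,\cdot)+h\sigma$ wherever $h>0$.

**Lemma 3.2.** *A non-constant $J_\beta$-holomorphic map from a closed connected Riemann surface to $W$ exists only if $\beta=0$. It is then a branched cover of the zero section.*

*Proof.* The fibres contain no closed curves. Hence such a map consists of a branched cover $f$ of $\Sigma$ and a section $s$ of $f^*N$ with $\bar\partial s+f^*\beta=0$. The form $f^*\beta$ is harmonic and $\bar\partial$-exact, so it vanishes. Then $s$ is a holomorphic section of a negative bundle, so $s=0$. ∎

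### 3.2 Shrinking the model

**Lemma 3.3.** *The form $\omega_*$ has a Liouville field tangent to the marked fibres whose backward flow $\phi_T$, $T\ge0$, satisfies*
$$|v\circ\phi_T|\le e^{-9T/20}|v|,\qquad \|d\phi_T\|\le C_Re^{T/5}\ \text{ on }W_R .$$

*Proof.* It suffices to work over $\Sigma_1$. Write $\beta=\beta_*$. In normal coordinates at each marked point, let $Y=\frac12\chi(|z|)z$. Here $\chi=1$ near $0$, $\chi=0$ for $|z|\ge\epsilon$, and $-\epsilon\le |z|\chi'\le0$. Then $|Y|\le\epsilon$, and the symmetric part of $\nabla Y$ lies between $-O(\epsilon)$ and $\frac12+O(\epsilon)$.

Let $p=\varpi(v,\beta\,\cdot)$, regarded as a covector on $\Sigma_1$. Consider the primitive
$$\lambda_\beta-d\,\varpi(v,\beta Y)=\varpi(\tfrac12v+\beta Y,\eta)+\tfrac12p+|\beta|^2\iota_Y\sigma-\varpi(v,\nabla(\beta Y)).$$
Let $Z$ be its Liouville field, and put $\zeta=d\pi(Z)-Y$. Comparison with (3.1) gives
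$$\nabla_Zv=\tfrac12v-\beta\zeta,\qquad (|\beta|^2+\kappa)\,\iota_\zeta\sigma=\tfrac12p-p\circ\nabla Y-\varpi(v,(\nabla\beta)Y)-\kappa\,\iota_Y\sigma .\tag{3.2}$$
At a marked point $Y=0$ and $\nabla Y=\frac12\mathrm{id}$, so $Z$ is tangent to that fibre. Along the zero section, $Z=Y$.

The first equation gives $Z|v|^2=|v|^2+2\langle p,\iota_\zeta\sigma\rangle$. We have $|p|\le|\beta||v|$, the function $|\beta|$ is bounded below, and
$$\frac{\kappa|\beta|}{|\beta|^2+\kappa}\le\frac{\sqrt\kappa}{2}\le C|v|.$$
The second equation therefore yields $\langle p,\iota_\zeta\sigma\rangle\ge-O(\epsilon)|v|^2$. For small $\epsilon$ we obtain $Z|v|^2\ge\frac9{10}|v|^2$, which proves the first estimate.

Along the zero section, $d\phi_T$ is block triangular. Its tangential block has norm at most $e^{O(\epsilon)T}$, and its normal block has norm at most one. So for small $\epsilon$ there is $T_0$ with $\|d\phi_{T_0}\|<e^{T_0/5}$ on the zero section, hence on some $W_{\epsilon'}$. The set $W_{\epsilon'}$ is invariant, and $W_R$ enters it in bounded time. Iteration gives the second estimate. ∎

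### 3.3 The twist family

Let $\mathbb D$ be the unit ball in the space of harmonic forms on $\Sigma$, for the norm $\|\beta\|^2=\int|\beta|^2\sigma$. Let $k$ be its complex dimension and $g(\Sigma)$ the genus. By Riemann–Roch,
$$k=-c_1(TW)[\Sigma]+(n-3)(g(\Sigma)-1),$$
in agreement with (2.1). To $\beta\in\mathbb D$ we attach the exact two-form
$$\mu_\beta=\tfrac12\big(\nu^{-1}\|\beta\|^2-|\beta|^2\big)\sigma.$$
We thus regard a point of $\mathbb D$ as a pair $b=(\beta,\mu)$.

Put $\beta_1=\beta_*/\|\beta_*\|$. Let $I$ be the arc of pairs running linearly from $b_*=(\beta_*,0)$ to $(\beta_1,0)$, and then to $(\beta_1,\mu_{\beta_1})\in\partial\mathbb D$. We regard $I$ as attached to $\mathbb D$ at this last point.

**Lemma 3.4.** *There are $R$ and $c_*>0$, independent of $\nu$, and closed forms $\omega_b$ on $W_R$, $b=(\beta,\mu)\in\mathbb D\cup I$, with $\omega_{b_*}=\omega_*$ and the following properties.*

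1. *The difference $\omega_b-\omega_*$ has a primitive which is supported in the interior of $W_R$ and vanishes on vectors tangent to the fibres.*
2. *On $W_{R/2}$ we have $\omega_b=d\lambda_\beta+\mu$.*
3. *The form $\omega_b$ is non-degenerate, except along the zero section when $b=0$.*
4. *For $b\in\partial\mathbb D\cup I$, it remains non-degenerate after adding any two-form of norm less than $c_*/\nu$.*

*Proof.* The mean value inequality on discs of fixed radius bounds $\sup|\beta|$ independently of $\nu$. Hence $\mu$ is uniformly bounded. It also has $L^1$-norm at most one and integral zero.

We claim that $\mu$ has a uniformly bounded primitive $\vartheta$, depending linearly on $\mu$. Use a partition of unity invariant under the deck group to write $\mu=\sum\mu_i$, with $\mu_i$ supported near the $i$-th sheet. Let $p_i=\int\mu_i$, and let $\tau_i$ be the translates of a bump form of integral one. Each $\mu_i-p_i\tau_i$ has a bounded primitive supported near the $i$-th sheet. The remainder is
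$$\sum p_i\tau_i=\sum(p_1+\dots+p_i)(\tau_i-\tau_{i+1}),$$
whose coefficients are bounded by one. This proves the claim.

Choose a cut-off function $\chi$ equal to one on $[0,\frac12]$ and to zero near $1$, and put
$$\omega_b=\omega_*+d\Big(\chi(|v|/R)\big(\varpi(v,\beta-\beta_*)+\vartheta\big)\Big).$$
Properties 1 and 2 are immediate.

On $R/2\le|v|\le R$, substitute $v=Rv'$. Then $R^{-2}\omega_b=d\lambda_0+O(R^{-1})$, uniformly in $b$ and $\nu$, and $d\lambda_0$ is symplectic for $v'\ne0$. We fix $R$ so large that $\omega_b$ is uniformly non-degenerate on this region.

On $W_{R/2}$ we have $\omega_b=\varpi(\eta\,\cdot,\eta\,\cdot)+h\sigma$. For $b\in\mathbb D$,
$$h=\tfrac12|\beta|^2+\tfrac1{2\nu}\|\beta\|^2+\kappa,$$
which gives property 3. On $\partial\mathbb D$ we have $h\ge1/2\nu$. On $I$ we have $h\ge c/\nu$, because $|\beta_1|^2\ge c/\nu$. In both cases $\omega_b(\xi,J_\beta\xi)\ge (c/\nu)|\xi|^2$, and $J_\beta$ is uniformly bounded. This gives property 4. ∎

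## 4 From twists to spheres of balls

**Definition 4.1.** Let $\Omega_*$ be admissible of capacity $a$. A *model embedding of size $\rho$* is an embedding $e:W_R\to X$ such that $e^*\Omega_*=\rho\,\omega_*$ and $e^{-1}(D)$ is a union of fibres, at least one of which maps to an exceptional divisor.

Its class $A=e_*[\Sigma]$ has $\Omega_*(A)=0$ and $|m|>0$. For $b\in\mathbb D\cup I$, set
$$\Omega_b=\Omega_*+\rho\,e_*(\omega_b-\omega_*).$$
These forms are cohomologous to $\Omega_*$ and have the same restriction to $D$.

Choose a closed form $\theta_e$ in the class $\sum\mathrm{PD}(E_i)$ with $e^*\theta_e=|m|\sigma/\nu$. This is possible because $W_R$ retracts to $\Sigma$. For small $\delta$, the forms
$$\Omega_{\beta,s}=\Omega_\beta+s\theta_e,\qquad(\beta,s)\in\mathbb D\times[0,\delta]\setminus\{(0,0)\},$$
are admissible of capacity $a-s=(a_1-s,\dots,a_r-s)$. Indeed, on $e(W_{R/2})$ the new term increases $h$, and elsewhere non-degeneracy is an open condition.

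This parameter space, with $I$ attached, is contractible. By Lemma 2.1, a realisation of $\Omega_*$ extends to embeddings $\varphi_{\beta,s}$. We call
$$x_e:\partial\mathbb D=S^{2k-1}\to\mathcal E(a),\qquad\beta\mapsto\varphi_{\beta,0},$$
the *twist sphere*. It lies in the component of the embedding realising $\Omega_*$. After restriction to balls of capacity $a-s$, it is null-homotopic by means of the $\varphi_{\beta,s}$. So its jet is null-homotopic.

### 4.1 Detection

**Proposition 4.2.** *Let $e_1,\dots,e_q$ be model embeddings for $\Omega_*$ with distinct classes $A_\tau$, the same genus $g$ and the same negative Chern number. Suppose that $k\ge2$ and $H_{2k}(\mathrm{Conf}_r(M\setminus H);\mathbb Q)=0$. Then their twist spheres are linearly independent in $\pi_{2k-1}\mathcal E(a)\otimes\mathbb Q$.*

*Proof.* Suppose that $\sum n_\tau x_{e_\tau}=0$ with integer coefficients. This gives a map to $\mathcal E(a)$ from a $2k$-sphere with $\sum|n_\tau|$ holes, whose boundary values are the twist spheres with the appropriate orientations.

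For small $s>0$, restrict this family to capacity $a-s$. To each boundary component attach the collar
$$(\beta,u)\mapsto\varphi_{\beta,us}|_{\bigsqcup B(a_i-s)},\qquad u\in[0,1],$$
followed by the disc $\beta\mapsto\varphi_{\beta,s}$. We obtain a map $S^{2k}\to\mathcal E(a-s)$. In its bundle of blow-ups, $A_\tau$ has area $s|m_\tau|$. We count curves in this class when $s$ is small.

Over each disc, choose almost complex structures on $X$, independent of $s$, which equal $J_\beta$ on $e(W_{R/2})$ and are compatible with $\Omega_\beta$ outside $e(W_{R/4})$. They are tamed by $\Omega_{\beta,s}$ for small $s>0$. Extend them over the collars and the holed sphere, continuously in $s\in[0,\delta]$.

Over the collars and the holed sphere, the forms remain symplectic at $s=0$. By compactness, all non-constant closed curves there have area at least some $\hbar>0$, independent of $s$. So for small $s$ there are none in class $A_\tau$.

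Now consider a disc belonging to $e=e_{\tau'}$. The monotonicity lemma gives a similar lower bound for the area of any closed curve leaving $e(W_{R/3})$. For small $s$, a curve in class $A_\tau$ therefore lies inside the model. By Lemma 3.2 it lies over $\beta=0$ and covers the zero section. Thus $A_\tau$ is a positive multiple of $A_{\tau'}$. Comparing Chern numbers shows that $\tau=\tau'$ and that the degree is one.

A stable map of genus $g$ and degree one onto $\Sigma$ is an isomorphism. Hence the moduli space over this disc is one point, without automorphisms. Its normal deformation operator, including the parameter, is
$$(\xi,\dot\beta)\mapsto\bar\partial\xi+\dot\beta.$$
This is an isomorphism by Hodge theory, since $H^0(N)=0$. The point is therefore regular.

It follows that $GW_{g,A_\tau}=\pm n_\tau$. Lemma 2.2 gives $n_\tau=0$. ∎

### 4.2 Enlarging the ball

**Proposition 4.3.** *Let $r=1$, and let $e$ be a model embedding of size $\rho$ for a form $\Omega_*$ of capacity $a'$. Let $\theta$ be a closed form in the class $\mathrm{PD}(E)$. Suppose that $\Omega_*-t\theta$ is admissible for $0\le t\le\Delta$, that $\Omega_*-\Delta\theta$ is realised by $\varphi_0\in\mathcal E(a'+\Delta)$, and that*
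$$\Delta\,\sup|e^*\theta|<c_*\rho/\nu .\tag{4.1}$$
*Then the component of $\varphi_0$ contains a sphere whose restriction to $B(a')$ is homotopic to a twist sphere of $e$.*

*Proof.* For $b\in\partial\mathbb D\cup I$ and $0\le t\le\Delta$, consider $\Omega_b-t\theta$. It is non-degenerate on the image of $e$ by Lemma 3.4(4). Outside that image, and after restriction to $D$, it agrees with $\Omega_*-t\theta$. So it is admissible.

Attach $(\partial\mathbb D\cup I)\times[0,\Delta]$ to the parameter space used to define the twist sphere. The result is still contractible, so the realisation by $\varphi_0$ extends over it. Take the sphere at $t=\Delta$. Restricting the spheres at intermediate values of $t$ to $B(a')$ gives the homotopy. ∎

## 5 Long isotropic surfaces

### 5.1 The $h$-principle

We use the Gromov–Lees $h$-principle for isotropic immersions in its relative, parametric and $C^0$-dense form ([Gr2, §3.4.2], [EM]). Combined with the isotropic neighbourhood theorem [We], it reads as follows.

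**Lemma 5.1.** *Let $K$ be a compact isotropic surface in a symplectic manifold $W$, let $K_0\subset K$ be a compact subsurface, and let $(X,\Omega)$ have the same dimension as $W$. Suppose given a symplectic immersion of a neighbourhood of $K_0$ into $X$, and an extension $f:K\to X$ of its restriction to $K_0$. Assume that $f$ is covered by a symplectic bundle isomorphism $TW|_K\to f^*TX$ extending the differential, and that $[f^*\Omega]=0$ in $H^2(K,K_0;\mathbb R)$.*

*Then there is a symplectic immersion of a neighbourhood of $K$ which agrees with the given one near $K_0$ and is $C^0$-close to $f$ on $K$. The same holds for compact families of such data.*

We apply this with $K$ in the zero section. Near each marked point which is to map to $D$, we prescribe a local symplectomorphism taking the fibre to $D$. Such a germ exists by the relative Darboux theorem. We arrange that $f$ avoids $D$ elsewhere. The resulting immersion then pulls $D$ back to exactly these fibres, in a thin enough neighbourhood of $K$.

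Maps $f$ of this kind exist in any class $\Gamma-\sum m_iL_i$ with $m_i\ge0$, provided that $\Gamma$ is represented by a surface of the given genus meeting $H$ transversally and positively. To see this, push $m_i$ small discs of that surface through the $i$-th blown-up point, within $M\setminus H$, so that they are holomorphic near it. Lift to $X$. Each intersection with $D$ is positive, so it can be matched with the prescribed germ.

### 5.2 Immersed construction

From now until the end of Section 5, $r=1$. We treat two cases together.

- (i) $M=\mathbb{CP}^n$, $\Gamma$ is the line class, $g=0$, and $a<\frac{n-1}{n+1}$.
- (ii) $H=\emptyset$, $\Gamma$ is a class with $\omega(\Gamma)>0$ represented by a surface of genus $g$, and $a$ is small.

Take $\Sigma_1$ of genus $g+1$ and all $e_l=2$. Each $K\otimes N_l^*$ has degree $2(g+1)$ and is therefore globally generated. As $n-1\ge2$, a nowhere vanishing $\beta_*$ exists. We have
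$$c_1(TW)[\Sigma_1]=-c_0,\qquad c_0=2g+2(n-1).$$

There are pairs $(d,m)$ of positive multiples of $c_0$, with $m\to\infty$, such that
$$a':=d\,\omega(\Gamma)/m\qquad\text{satisfies}\qquad 0\le a-a'\le Cm^{-2}.\tag{5.1}$$
If $a/\omega(\Gamma)$ is irrational, multiply its lower convergents by $c_0$. If it is rational, take $a'=a$ and use multiples. Put
$$A=d\Gamma-mL,\qquad \nu=-c_1(A)/c_0=\big((n-1)m-d\,c_1(\Gamma)\big)/c_0 .$$
In case (i), $cm\le\nu\le Cm$ by the bound on $a$. In case (ii), we take $a$ small enough that the same estimate holds and $\nu\ge d$. Choose an integer $b$ bounding $d/\nu$ and $m/\nu$, and mark $2b$ points on $\Sigma_1$.

Fix $\varphi_0\in\mathcal E(a)$, with blow-up form $\Omega^a$, and a Darboux ball $O\subset X\setminus D$. Choose a closed form $\theta$ in the class $\mathrm{PD}(E)$ which vanishes on $O$. For $a'$ near $a$, the form $\Omega^{a'}=\Omega^a+(a-a')\theta$ is admissible of capacity $a'$.

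**Proposition 5.2.** *There is $\epsilon>0$ such that, for all these pairs with $m$ large, there is a symplectic immersion*
$$\iota:(W_\epsilon,\omega_*)\to(X,\Omega^{a'})$$
*over $\Sigma_\nu$. It represents $A$, the set $\iota^{-1}(D)$ is a union of marked fibres, and its derivatives are bounded independently of $\nu$.*

*Proof.* Write $A=A_1+\dots+A_\nu$, where $A_i=d_i\Gamma-m_iL$ and
$$d_i=\lfloor id/\nu\rfloor-\lfloor(i-1)d/\nu\rfloor,\qquad m_i=\lfloor im/\nu\rfloor-\lfloor(i-1)m/\nu\rfloor.$$
Then $0\le d_i,m_i\le b$, and $d_i\le1$ in case (ii). So each $d_i\Gamma$ is represented by a surface of genus $g$, meeting $H$ positively in at most $b$ points.

The partial sum $S_i=A_1+\dots+A_i$ differs from $(i/\nu)A$ by a bounded amount. Consequently the real numbers and integers
$$x_i=-\Omega^{a'}(S_i),\qquad \ell_i=-c_1(S_i)-ic_0$$
are uniformly bounded. Both vanish for $i=0$ and $i=\nu$.

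Fix a unitary trivialisation of $TW$ along $\gamma$. For $x$ in a large compact interval and $\ell$ in a finite set, choose germs $h_{x,\ell}$ of symplectic immersions from a neighbourhood of $\gamma$ in $W$ to $O$, smoothly in $x$. We require that $h_{x,\ell}(\gamma)$ enclose area $x$ and that the complex determinant of the differential have winding number $\ell$. These exist because immersed loops in $O$ can enclose any area, and the neighbourhood theorem for isotropic curves allows any normal framing.

Let $K$ be $\Sigma_1$ cut along $\gamma$. We apply Lemma 5.1 to $K$, with boundary germs $h_{x,\ell}$ and $h_{x',\ell'}$. We choose $f$ so that capping off its boundary in $O$ gives $A_i$, and so that it meets $D$ only at marked points. With suitable orientation conventions, the area condition and the bundle condition are
$$x-x'=\Omega^{a'}(A_i),\qquad \ell-\ell'=c_1(A_i)+c_0 .$$

There are finitely many possibilities for $(A_i,\ell)$. For each of them, the remaining parameter $(x,a')$ ranges over a compact rectangle. The parametric statement therefore gives a compact family of immersions, defined on a common neighbourhood of $K$.

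On the $i$-th sheet of $\Sigma_\nu$, use the member with $(x,\ell)=(x_{i-1},\ell_{i-1})$ and class $A_i$. Consecutive pieces agree near their common boundary, as do the last and the first. They glue to give $\iota$, and compactness gives the uniform bounds. ∎

### 5.3 Removing the double points

Since $\iota$ is symplectic with bounded derivatives, it is uniformly bi-Lipschitz on balls of a fixed radius.

**Proposition 5.3.** *For large $\nu$ there is a compactly supported Hamiltonian diffeomorphism $\psi$ of the interior of $W_\epsilon$, preserving the marked fibres and with uniformly bounded differential, such that $\iota\circ\psi$ is injective on*
$$\{|v|\le c\,\nu^{-1/4}/\log\nu\}.$$

*Proof.* We perturb at random twice. The first perturbation spreads out the sheets, and the second separates them.

*The perturbations.* Cover the zero section over $\Sigma_1$ by finitely many Darboux charts modelled on $\mathbb C\times\mathbb C^{n-1}$. Choose them so that the zero section is a graph over the first factor, and so that a marked fibre meeting a chart is $\{0\}\times\mathbb C^{n-1}$. Lift the charts to $\Sigma_\nu$.

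Given a small $\lambda$, use square grids of side $\lambda$ in the first factors, with $0$ at the centre of a square. This covers $\Sigma_\nu$ by cells $Q$ of diameter comparable to $\lambda$, with bounded overlap.

For each cell, cut off linear functions to obtain Hamiltonians $H_{Q,u}$, linear in $u\in\mathbb C^{n-1}$, such that:

- $H_{Q,u}$ is supported within distance $C\lambda$ of $Q$ and has second derivatives $O(|u|)$;
- its vector field is $(0,\lambda u)$ within distance $c\lambda$ of $Q$;
- it is independent of the first coordinate near a marked fibre.

Choose the $u_Q$ independently and uniformly in a ball of sufficiently small fixed radius. Let $\psi_\lambda$ be the time-one map of $\sum H_{Q,u_Q}$. It preserves the marked fibres, is $2$-bi-Lipschitz, and moves points by $O(\lambda)$. Its restriction to a cell depends only on the parameters of boundedly many nearby cells.

Freeze all parameters except $u_Q$. After rescaling by $\lambda$, the map $(z,u_Q)\mapsto\psi_\lambda(z)$, for $z\in Q$, is $C^1$-close to $(z,u)\mapsto z+(0,\lambda u)$. It is therefore an embedding with Jacobian comparable to $\lambda^{2n-2}$.

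Let $\iota'$ be any uniformly locally bi-Lipschitz map to $X$, let $S\subset X$, and let $t\le\lambda$. If $\iota'\psi_\lambda(Q)$ comes within distance $t$ of $S$, then a part of $Q$ of area at least $ct^2$ maps to the $Ct$-neighbourhood $S^{Ct}$. By Fubini's theorem,
$$\mathbb P\big[\mathrm{dist}(\iota'\psi_\lambda(Q),S)\le t\big]\le \frac{C\,\mathrm{vol}(S^{Ct})}{t^2\lambda^{2n-2}} .\tag{5.2}$$
As $n\ge3$, this is at most $C(t/\lambda)^4$ when $S$ is a point. It is at most $C(t/\lambda)^2$ when $S$ is a uniformly Lipschitz image of a cell.

*Spreading.* Fix a small $\lambda_1$, independent of $\nu$, and put $\lambda=\nu^{-1/4}$. Apply the perturbation at scale $\lambda_1$; there are $O(\nu)$ cells. By (5.2), the image of a given cell meets a given ball of radius $C\lambda$ with probability $O(1/\nu)$.

Divide the cells into boundedly many classes so that, within each class, they depend on disjoint sets of parameters. The probability that at least $q$ cells of one class meet the ball is at most $C^q/q!$. Take $q=\lceil\log\nu\rceil$. This bound decays faster than any power of $\nu$, whereas $X$ is covered by $O(\lambda^{-2n})$ balls of radius $\lambda$.

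Hence we can choose $\psi_{\lambda_1}$ so that, for $\iota'=\iota\psi_{\lambda_1}$, every ball of radius $C\lambda$ meets the images of only $O(\log\nu)$ cells of size $\lambda_1$. It then meets the images of only $O(\log\nu)$ cells of size $\lambda$.

*Separating.* Now perturb at scale $\lambda$. Call two cells *partners* if they are at distance at least $\lambda_1/2$ in $\Sigma_\nu$, while their images under $\iota'$ are within $C\lambda$ of each other. Here $C$ is large compared with the displacement caused by $\psi_\lambda$. Each cell has $O(\log\nu)$ partners.

Put $t=\lambda/\log\nu$. For a pair of partners, consider the event that their images under $\iota'\psi_\lambda$ come within distance $t$. The two cells depend on disjoint sets of parameters, so by (5.2) this event has probability $O((\log\nu)^{-2})$. It is mutually independent of all but $O(\log\nu)$ of the other such events. For large $\nu$, the Lovász local lemma [AS, Chapter 5] gives a choice for which none of them occurs.

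Set $\psi=\psi_{\lambda_1}\psi_\lambda$. Points of the zero section at distance at least $\lambda_1$ now have images at distance greater than $t$. Thus two points of $\{|v|\le ct\}$ with the same image lie over points at distance less than $\lambda_1$. They coincide, since $\iota\psi$ is injective on balls of that size when $\lambda_1$ is small. ∎

## 6 Proofs of the main results

### 6.1 One ball

*Proof of Theorems 1.1 and 1.3.* Use case (i) of Section 5.2 for Theorem 1.1, and case (ii) for Theorem 1.3. In the latter, we also take $a_0$ below the Gromov width of $M$. For each large pair $(d,m)$, put
$$\rho=e^{-T}=\nu^{-3/5},\qquad e=\iota\circ\psi\circ\phi_T:W_R\to X .$$

By Lemma 3.3, $\phi_T(W_R)$ lies in $\{|v|\le R\nu^{-27/100}\}$. Since $27/100>1/4$, Proposition 5.3 shows that $e$ is an embedding for large $\nu$. Both $\psi$ and $\phi_T$ preserve the marked fibres. So $e$ is a model embedding of size $\rho$ for $\Omega^{a'}$.

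Its parameter is $k=\nu(n-1)(g+2)$, which exceeds $n$ for large $\nu$. Hence $H_{2k}(M\setminus H;\mathbb Q)=0$. By Proposition 4.2, any twist sphere of $e$ has infinite order in $\pi_{2k-1}\mathcal E(a')$.

It remains to enlarge the ball from $a'$ to $a$. Lemma 3.3 gives $\|de\|\le C\nu^{3/25}$. Together with (5.1), this yields
$$(a-a')\sup|e^*\theta|\le C\nu^{-2+6/25}=C\nu^{-44/25},\qquad\text{whereas}\qquad \rho/\nu=\nu^{-40/25}.$$
Thus (4.1) holds for large $\nu$.

Proposition 4.3 provides a sphere in $\mathcal E(a)$, in the component of $\varphi_0$, which restricts to a twist sphere. It therefore has infinite order. Its jet is null-homotopic, because restriction does not change the jet. So $\mathcal K_{2k-1}(a;M\setminus H)\ne0$, and $k\to\infty$ with $m$. ∎

*Proof of Corollary 1.2.* Let $G$ be the group in question. By isotopy extension, restriction to $B(a)$ is a fibration
$$G\to\mathrm{Symp}_c(\mathbb B)\to\mathcal E(a;\mathbb B)$$
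over a union of components. Conjugation by dilations and then translations deforms any compact family in $\mathrm{Symp}_c(\mathbb B)$ to one supported outside $B(a)$. So the second map vanishes on homotopy groups. Hence $\pi_{j+1}\mathcal E(a;\mathbb B)$ injects into $\pi_jG$, and Theorem 1.1 applies. ∎

### 6.2 Two balls

*Proof of Theorem 1.4.* Let $n=3$, and let $\Gamma$ be the line class. Consider a class
$$A=d\Gamma-m_1L_1-m_2L_2,\qquad m_i\ge0,$$
with $d=m_1a_1+m_2a_2$ and $k=2(m_1+m_2)-4d\ge2$.

Take $\Sigma_1=\mathbb{CP}^1$ and $N=\mathcal O(-2)\oplus\mathcal O(-k)$, with $d+m_1+m_2$ marked points. The bundle $K\otimes N^*$ has a trivial summand, so $\beta_*$ exists. Moreover $c_1(TW)[\Sigma_1]=-k=c_1(A)$.

Lemma 5.1 gives a symplectic immersion of a neighbourhood of the zero section in class $A$, meeting $D$ in the marked fibres. A generic Hamiltonian perturbation makes it an embedding near the zero section, since $2+2<6$. Composing with $\phi_T$ for large $T$ gives a model embedding.

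The space $\mathrm{Conf}_2(\mathbb B)$ is homotopy equivalent to $S^5$, so its homology vanishes in degree $2k$. By Proposition 4.2, the rank of $\pi_{2k-1}\mathcal E(a)$ is at least the number of such classes $A$.

For $a=(3/5,1/5)$, let $d$ be any positive odd integer, and take
$$m_1=\frac{3d-1}{2},\qquad m_2=\frac{d+3}{2}.$$
These give infinitely many classes with $k=2$.

In general, let $q$ be a common denominator of $a_1$ and $a_2$. Put $u_1=q(4a_1-2)$ and $u_2=q(2-4a_2)$, both positive. The pairs
$$(m_1,m_2)=(0,q)+jq\,(u_2,u_1),\qquad j\ge0,$$
give infinitely many classes with $k=u_2$, which is a positive even integer. ∎

**Remark 6.1.** The same argument, applied to one ball and the class $\Gamma-3L$, shows that $\mathcal K_3(1/3;\mathbb B)\neq0$ in dimension six. Since $\pi_3U(3)=\mathbb Z$, the group $\pi_3\mathcal E(1/3;\mathbb B)$ has rank at least two.

## References

[AKP1] S. Anjos, J. Kędra, M. Pinsonnault, *Embeddings of symplectic balls into the complex projective plane*, arXiv:2307.00556.

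[AKP2] S. Anjos, J. Kędra, M. Pinsonnault, *Embedding more than 8 symplectic balls in $\mathbb{CP}^2$*, arXiv:2605.24161.

[ALP] S. Anjos, F. Lalonde, M. Pinsonnault, *The homotopy type of the space of symplectic balls in rational ruled 4-manifolds*, Geom. Topol. 13 (2009).

[AS] N. Alon, J. Spencer, *The probabilistic method*, Wiley.

[CM] J. Chaidez, M. Munteanu, *Essential tori in spaces of symplectic embeddings*, arXiv:1903.08340.

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the $h$-principle*, AMS, 2002.

[FO] K. Fukaya, K. Ono, *Arnold conjecture and Gromov–Witten invariant*, Topology 38 (1999).

[GG] M. Gromov, L. Guth, *Generalizations of the Kolmogorov–Barzdin embedding estimates*, Duke Math. J. 161 (2012).

[Gr1] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[Gr2] M. Gromov, *Partial differential relations*, Springer, 1986.

[Kr] P. Kronheimer, *Some non-trivial families of symplectic structures*, preprint.

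[LO] H.-V. Lê, K. Ono, *Parameterized Gromov–Witten invariants and topology of symplectomorphism groups*, arXiv:0704.3899.

[LP] F. Lalonde, M. Pinsonnault, *The topology of the space of symplectic balls in rational 4-manifolds*, Duke Math. J. 122 (2004).

[Mc] D. McDuff, *Blow ups and symplectic embeddings in dimension 4*, Topology 30 (1991).

[MP] D. McDuff, L. Polterovich, *Symplectic packings and algebraic geometry*, Invent. Math. 115 (1994).

[MW] C. Y. Mak, W. Wu, *Dehn twists exact sequences through Lagrangian cobordism*, arXiv:1509.08028.

[Pi] M. Pinsonnault, *Symplectomorphism groups and embeddings of balls into rational ruled 4-manifolds*, Compos. Math. 144 (2008).

[Ru] Y. Ruan, *Virtual neighborhoods and pseudo-holomorphic curves*, arXiv:alg-geom/9611021.

[Se1] P. Seidel, *On the group of symplectic automorphisms of $\mathbb CP^m\times\mathbb CP^n$*, Amer. Math. Soc. Transl. 196 (1999).

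[Se2] P. Seidel, *Lectures on four-dimensional Dehn twists*, Lecture Notes in Math. 1938, Springer, 2008.

[We] A. Weinstein, *Lectures on symplectic manifolds*, CBMS 29, AMS, 1977.
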